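\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CH}{{\rm CH}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}

\title{Universally defined cycles on powers of smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract} The Chow classes that are defined, compatibly with
base change, on the fibre powers of all smooth families of a given
relative dimension are shown to be the polynomials in diagonals and
Chern classes, as conjectured by Voisin. The motivic crepant resolution
conjecture for the Hilbert schemes of points on an arbitrary smooth
projective complex surface is deduced. \end{abstract}
\maketitle

Let $K$ be a field, $\Lambda$ be a commutative ring, and $d,k\ge 1$,
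$r\ge 0$ be integers. A {\sl smooth variety} means a smooth
quasi-projective $K$-scheme, and $\CH^{\bullet}$ is its Chow ring
tensored with $\Lambda$. A {\sl family} is a smooth morphism $X\to B$
of smooth varieties, of pure relative dimension $d$, together with a
vector bundle ${\mathcal E}$ of rank $r$ on $X$. Neither properness nor
connectedness is required. Denote by $X^{k/B}$ the $k$-th fibre power.

A {\sl universally defined cycle} $Z$ of codimension $w$ assigns a
class $Z(X)\in\CH^w(X^{k/B})$ to every family, subject to one condition:
if a family $X'\to B'$ is identified, along with its bundle, with the
base change of $X\to B$ by a morphism $B'\to B$, then $Z(X')$ is the
pull-back of $Z(X)$. For $r=0$ this notion is due to Voisin
\cite{V1,V2}, who asks in addition for compatibility with the
restriction to Zariski open subsets of $X$.

Set $R=\Lambda[c_1,\dots,c_d,c'_1,\dots,c'_r]$, with
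$\deg c_j=\deg c'_j=j$. For a partition $I$ of $\{1,\dots,k\}$ into
$|I|$ non-empty blocks let $\Delta_I:X^{I/B}\hookrightarrow X^{k/B}$ be
the corresponding diagonal. A homogeneous $P\in R^{\otimes I}$ gives a
class on $X^{I/B}$: for the variables of the block $b$ one substitutes
the Chern classes of $T_{X/B}$ and ${\mathcal E}$, pulled back from the
$b$-th factor. Since $\Delta_I$ is a closed embedding of smooth
$B$-schemes, $\Delta_{I\ast}$ commutes with base change, so
$\Delta_{I\ast}P$ is universally defined.

Voisin's conjecture \cite{V2} predicts that, for $K=\CC$ and $r=0$, all
her cycles are sums of these. Such a statement was announced for
surfaces in \cite[Theorem 5.12]{V1}. In \cite{V2} the case $k=1$ and a
variant for products of independent families are proved, and the case
of powers is left open, with some steps towards it. We obtain the
following results.
\begin{itemize}
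\item Any universally defined cycle is $\sum_I\Delta_{I\ast}P_I$ for a
unique collection of polynomials $P_I\in R^{\otimes I}$ (Theorem
\ref{main}). This holds for all $d,k,r$, over any field and with any
coefficients, in particular with integral ones.
\item Compatibility with the restriction to open subsets is automatic
(Corollary \ref{local}).
\item For $K=\Lambda=\CC$ and $r=0$, an identity between universally
defined cycles holds modulo rational equivalence for all smooth
varieties of dimension $d$ as soon as it holds in cohomology for one
disjoint union of products of projective spaces (Proposition
\ref{detect}).
\item For any smooth projective complex surface $S$, the series of
Chow-valued three-point Gromov--Witten classes of the Hilbert scheme
$S^{[n]}$, in the contracted curve classes, is a rational function
regular at $q=-1$. Its value there makes the Chow motive of $S^{[n]}$ an
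algebra isomorphic to the orbifold motive of $[S^n/{\mathfrak S}_n]$
(Theorem \ref{crepant}).
\end{itemize}

\subsection{Some motivation} A motivating analogue is Rovinsky's
classification \cite{Ro} of admissible semi-linear representations.
Over $\overline{{\mathbb Q}}$ these amount to coherent sheaves defined
compatibly on all smooth varieties. Such an object is first restricted
to projective and affine spaces, where it becomes equivariant under an
algebraic group and is described by tensors. It is then reassembled from
the powers of the ideal ${\mathfrak m}$ of the diagonal, whose graded
pieces ${\rm Sym}^j\Omega^1$ are told apart by the homotheties.

Both steps have counterparts for cycles, although no statement of \cite{Ro}
is needed. On families of vector spaces $Z$ gives characteristic classes
of general linear groups, hence polynomials. The ${\mathfrak m}$-adic
filtration enters through its Rees algebra: homotheties centred at the
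marked points degenerate any family to a family of vector spaces. The
difficulty is that the marked points can collide. We magnify the family
along the exceptional divisor of a blow-up of one collision stratum.
The cycle then splits into a term coming from a linear family and a
term coming from a family with fewer collisions, and the latter vanishes
by induction. The tools are classical: the deformation to the normal cone
\cite[Chapter 5]{Fu}, and a picture close to the ``screens'' of \cite{FM}.

Universality of {\sl numbers} attached to Hilbert schemes is known from
\cite{EGL,Li,Re}. Ruan's cohomological crepant resolution conjecture for
$S^{[n]}$ is proved in \cite{Ch} for toric surfaces, in \cite{LQ} for
simply connected ones, and in \cite{Ne} in general. Its motivic version
is treated in \cite{FTV} for abelian surfaces and in \cite{FT2} for K3
surfaces, where there are no quantum corrections. In the presence of
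corrections, their convergence in Chow groups is an obstacle even to
stating it, cf. \cite[\S 2.4]{FT1}. The idea of applying universally
defined cycles to Hilbert schemes comes from \cite{V1} and \cite{FT2},
and a reduction to toric surfaces is used, in cohomology, in \cite{LQ}.

\subsection{Notation} A {\sl pointed family} $(X,x)$ is a family $X\to B$
with $k$ sections $x=(x_1,\dots,x_k)$, which may meet. Regarding $x$ as
a map $B\to X^{k/B}$, set $Z(X,x)=x^{\ast}Z(X)\in\CH^w(B)$. This class is
compatible with base change. For an open $U\subseteq X^{k/B}$ the family
$X\times_BU\to U$ has tautological sections $x$, and
\begin{equation}\label{taut} Z(X\times_BU,x)=Z(X)|_U. \end{equation}

The {\sl type} of a point of $X^{k/B}$ is the partition whose blocks
are the groups of coinciding coordinates. The least element of a block
$b$ is denoted by $o(b)$. For a vector bundle $V$ we write
${\rm tot}(V)$ for its total space and $\PP(V)$ for the bundle of its
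lines.

\subsection{Structure of the paper} In \S\ref{linear} we attach
polynomials to $Z$ by evaluating it on linear families. In
\S\ref{magnif} we describe the modification of a family which produces
linear families. The conjecture is proved in \S\ref{separ}. The passage
from cohomology to Chow groups is given in \S\ref{cohom}, and it is
applied to Hilbert schemes in \S\ref{hilb}, using \cite{dCM} and \cite{Ch}.

\section{Restrictions to linear families}\label{linear}
In this section we check that there are no relations between the cycles
$\Delta_{I\ast}P$, and construct a polynomial $\theta_I(Z)$ for each
partition $I$. The first lemma is well known, cf.
\cite[Theorem 1.3]{To}.

\begin{lemma}\label{char} Suppose that a class in $\CH^w(Y)$ is assigned
to each smooth variety $Y$ with vector bundles $V_1,\dots,V_s$ of fixed
ranks, compatibly with isomorphisms and pull-backs. Then it is given by
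a unique homogeneous polynomial over $\Lambda$ in the Chern classes of
$V_1,\dots,V_s$. \end{lemma}
{\it Proof.} Let $Y_m$ be the product of the Grassmannians of quotients
of $K^m$ of the given ranks. For $m$ large the monomials of degree $w$
in the Chern classes of the universal quotients form a basis of
$\CH^w(Y_m)$. So the class on $Y_m$ is given by a unique polynomial. The
embeddings $Y_m\subset Y_{m+1}$ show that it does not depend on $m$.

By \cite{Jo}, any $Y$ admits a torsor $Y'\to Y$ under a vector bundle
with $Y'$ affine, and then $\CH^w(Y)=\CH^w(Y')$. On $Y'$ the bundles
$V_j$ are globally generated, so they are pulled back from $Y_m$ for
all large $m$. \qed

\vspace{4mm}

An {\sl $I$-system} on a smooth variety $Y$ is a collection
$(V_b,F_b)_{b\in I}$ of vector bundles of ranks $d$ and $r$. Its
{\sl linear family} is $\bigsqcup_b{\rm tot}(V_b)\to Y$, with the bundle
pulled back from $F_b$ on the $b$-th summand. A choice of sections
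$v_i\in\Gamma(Y,V_b)$, for all $b$ and all $i\in b$, makes this family
pointed.

\begin{lemma}\label{unique} Let $Z=\sum_I\Delta_{I\ast}P_I$. If $Z$
vanishes on all linear families pointed by the zero sections then all
$P_I$ are zero. \end{lemma}
{\it Proof.} Otherwise choose $I$ with $P_I\neq 0$ and $|I|$ maximal.
Let $(X,x)$ be the linear family of an $I$-system, pointed by the zero
sections. The image of $x$ lies in the diagonal $\Delta_I$. It meets
$\Delta_J$ only if $J$ refines $I$, and in that case either $J=I$ or
$P_J=0$. By the self-intersection formula,
$$0=Z(X,x)=P_I\bigl(c(V_b),c(F_b)\bigr)\cdot\prod_{b\in I}c_d(V_b)^{\# b-1}.$$
By the uniqueness in Lemma \ref{char}, the product of $P_I$ with a
monomial is the zero polynomial. So $P_I=0$, a contradiction. \qed

\vspace{4mm}

For an $I$-system $(V_b,F_b)$ on $Y$ set
\begin{equation}\label{N}
N=\bigoplus_{b\in I}\ \bigoplus_{i\in b,\ i\neq o(b)}V_b,\qquad
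p:\PP(N\oplus\cO)\longrightarrow Y.\end{equation}
The components of the tautological inclusion
$\cO(-1)\to p^{\ast}(N\oplus\cO)$ in $N$ are sections $v_i$ of
$p^{\ast}V_b(1)$, for $i\in b$, $i\neq o(b)$. Put $v_{o(b)}=0$. Let
$(L_I,v)$ be the linear family of the $I$-system
$(p^{\ast}V_b(1),p^{\ast}F_b)$, pointed by these sections.

\begin{corollary}\label{theta} For any universally defined cycle $Z$ of
codimension $w$ there is a homogeneous $\theta_I(Z)\in R^{\otimes I}$ of
degree $w-d(k-|I|)$ such that
$$p_{\ast}Z(L_I,v)=\theta_I(Z)\bigl(c(V_b),c(F_b)\bigr)$$
for all $I$-systems. \end{corollary}
{\it Proof.} The formation of $(L_I,v)$ commutes with pull-backs of the
system. So does $p_{\ast}$, since $p$ is smooth and projective, of
relative dimension $d(k-|I|)$. Lemma \ref{char} applies. \qed

\vspace{4mm}

{\sc Example.} Let $k=2$, $Z$ be the class of the diagonal and $I$ have
one block. Then $Z(L_I,v)=c_d(p^{\ast}V(1))$ is the class of the section
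$\PP(\cO)\subset\PP(V\oplus\cO)$, and $\theta_I(Z)=1$.

\section{``Magnification''}\label{magnif}
In this section we replace the fibres of a family over a divisor of the
base by their tangent spaces at prescribed points. The construction is
the usual dilatation. We need to know what it does to the sections.

Let $f:Y\to D$ be a smooth morphism of smooth varieties of relative
dimension $d$, and $E\subset D$ be a smooth divisor. Let $(s_b)_{b\in I}$
be sections of $f$ such that the $s_b(E)$ are pairwise disjoint. Blow up
$C=\bigsqcup_bs_b(E)$ in $Y$ and remove the strict transform of
$f^{-1}(E)$. Denote the resulting smooth variety by $Y'$, and its map to
$Y$ by $\nu$. Set $T_b=s_b^{\ast}T_{Y/D}|_E$ and
$\cO_E(-E)=\cO_D(-E)/\cO_D(-2E)$.

\begin{lemma}\label{dilat} \begin{enumerate}
\item The morphism $Y'\to D$ is smooth of relative dimension $d$, and
$\nu$ is an isomorphism over $D-E$.
\item One has $Y'\times_DE=\bigsqcup_b{\rm tot}(T_b\otimes\cO_E(-E))$.
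On the $b$-th summand $\nu$ is the projection to $E$ followed by $s_b$.
\item A section $x$ of $f$ with $x|_E=s_b|_E$ lifts uniquely to a
section $x'$ of $Y'\to D$. Its restriction $x'|_E$ lies in the $b$-th
summand, and corresponds to the map
$$T_b^{\vee}\longrightarrow\cO_E(-E),\qquad
d\varphi\longmapsto x^{\ast}\varphi-s_b^{\ast}\varphi,$$
where $\varphi$ is a local function on $Y$.
\end{enumerate}\end{lemma}
{\it Proof.} Over $Y-C$ the variety $Y'$ is just $Y-f^{-1}(E)$. Consider
a point of $s_b(E)$. After shrinking $D$, let $t$ be an equation of $E$.
Choose a neighbourhood $W$ of the point, disjoint from the other parts
of $C$, and generators $y_1,\dots,y_d$ of the ideal of $s_b(D)$ on $W$
such that $(f,y):W\to D\times{\mathbb A}^d$ is \'etale. The ideal of $C$
on $W$ is $(t,y_1,\dots,y_d)$.

Blow-ups and strict transforms commute with \'etale base change. For
$D\times{\mathbb A}^d$, the complement of the strict transform of
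$\{t=0\}$ is the chart with the coordinates $u_l=y_l/t$. Hence
$\nu^{-1}(W)$ is the base change to $W$ of
$$D\times{\mathbb A}^d\longrightarrow D\times{\mathbb A}^d,\qquad
(z,u)\longmapsto(z,t(z)u).$$
In particular, it is \'etale over $D\times{\mathbb A}^d$, which gives
(1). Its part over $E$ is $(s_b(E)\cap W)\times{\mathbb A}^d$.

Replacing $y$ by $Ay$ and $t$ by $at$, for an invertible matrix $A$ and
a unit $a$, transforms the coordinates $u$ on this part by the
restriction of $a^{-1}A$ to $s_b(E)$. So they transform as the basis
$dy_l\otimes t^{-1}$ of $T_b^{\vee}\otimes\cO_E(E)$. This gives (2).

If $x|_E=s_b|_E$ then $x^{\ast}y_l$ is divisible by $t$, and the lift is
given by $u_l=x^{\ast}y_l/t$. It is unique since $D-E$ is dense. Write
$\varphi-f^{\ast}s_b^{\ast}\varphi=\sum_la_ly_l$. Then
$d\varphi=\sum_la_l\,dy_l$ in $T_b^{\vee}$, while
$$x^{\ast}\varphi-s_b^{\ast}\varphi\equiv
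\sum_ls_b^{\ast}a_l\cdot x^{\ast}y_l\bmod t^2.$$
This gives (3). \qed

\section{Separation of colliding points}\label{separ}
In this section we prove the conjecture, by induction on the collisions
that are allowed.

List the partitions of $\{1,\dots,k\}$ as $I_1,\dots,I_M$, so that
$|I_1|\ge\dots\ge|I_M|$. For a family $X\to B$ let
$U_j(X)\subseteq X^{k/B}$ be the set of points of the types
$I_1,\dots,I_j$. A point of the diagonal $\Delta_I$ has either type $I$
or a type with fewer blocks. Therefore $U_j(X)$ is the complement of the
union of the $\Delta_{I_l}$ with $l>j$, so it is open. One has
$U_0(X)=\emptyset$ and $U_M(X)=X^{k/B}$.

\begin{proposition}\label{step} Let $1\le j\le M$ and $I=I_j$. Suppose
that $Z(X)$ vanishes on $U_{j-1}(X)$ for all families $X$. Then $Z(X)$
and $\Delta_{I\ast}\theta_I(Z)$ have the same restriction to $U_j(X)$,
for all families $X$. \end{proposition}
{\it Proof.} The assumption implies that
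\begin{itemize} \item[$(\ast)$] $Z(X,x)=0$ for any pointed family all of
whose points have types among $I_1,\dots,I_{j-1}$, \end{itemize}
since then $x$ factors through $U_{j-1}(X)$.

Fix a family $X\to B$ and set $U=U_j(X)$. Let
$\delta:\Delta\hookrightarrow U$ be the part of the diagonal $\Delta_I$
lying in $U$. It is smooth and closed in $U$, all its points have type
$I$, and $U-\Delta=U_{j-1}(X)$. Let ${\rm pr}_i:U\to X$ be the
projections. They define the $I$-system
$$V_b={\rm pr}_{o(b)}^{\ast}T_{X/B}|_{\Delta},\qquad
F_b={\rm pr}_{o(b)}^{\ast}{\mathcal E}|_{\Delta}$$
on $\Delta$. The normal bundle of $\Delta$ in $U$ is the bundle $N$ of
(\ref{N}). Namely, for a local function $\varphi$ on $X$, the element
$d\varphi$ of the $i$-th summand of $N^{\vee}$ is the conormal class of
\begin{equation}\label{conormal}
{\rm pr}_i^{\ast}\varphi-{\rm pr}_{o(b)}^{\ast}\varphi,\qquad i\in b.
\end{equation}

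Let $D$ be the blow-up of $\Delta\times\{0\}$ in $U\times\PP^1$, and
$\rho:D\to U$ be the projection, which is a projective morphism. The
exceptional divisor is $E=\PP(N\oplus\cO)$, one has
$\cO_E(-E)=\cO(1)$, and $\rho|_E=\delta\circ p$. The fibre of $D$ over
$\infty\in\PP^1$ is a copy $U_{\infty}$ of $U$. The fibre over $0$ is the
sum of $E$ and the strict transform $\widetilde{U}$ of $U\times\{0\}$.
The latter is the blow-up of $\Delta$ in $U$, so it is smooth, and
$\widetilde{U}\cap E=\PP(N)$.\footnote{For $j=1$ one has $\Delta=U$,
$N=0$, $D=U\times\PP^1$, $E=U\times\{0\}$ and
$\widetilde{U}=\emptyset$. The argument includes this case.} Thus
\begin{equation}\label{divisors}
[U_{\infty}]=[E]+[\widetilde{U}]\quad\mbox{in }\CH^1(D).\end{equation}

Set $Y=X\times_BD$, with the sections $x_i$ induced by
${\rm pr}_i\circ\rho$. Over $E$ the sections of one block coincide, and
the sections of different blocks are disjoint. Apply Lemma \ref{dilat}
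with $s_b=x_{o(b)}$, and equip $Y'$ with the pull-back of ${\mathcal E}$.
We get a pointed family $(Y',x')$ over $D$. Let us restrict the class
$z=Z(Y',x')\in\CH^w(D)$ to the three divisors in (\ref{divisors}).

The divisor $U_{\infty}$ does not meet $E$. So over $U_{\infty}$ the
family is $X\times_BU$ with its tautological sections, and
$z|_{U_{\infty}}=Z(X)|_U$ by (\ref{taut}).

Over $E$, by Lemma \ref{dilat} (2), the family is the linear family of
the system $(p^{\ast}V_b(1),p^{\ast}F_b)$. By Lemma \ref{dilat} (3), the
section $x'_i|_E$ sends $d\varphi$ to the class in $\cO_E(-E)$ of the
pull-back of (\ref{conormal}). The pull-back of functions vanishing on
the centre of the blow-up induces the tautological surjection
$p^{\ast}(N\oplus\cO)^{\vee}\to\cO(1)$. Hence $x'_i|_E=v_i$, and
$z|_E=Z(L_I,v)$.

Finally, consider a point of $\widetilde{U}$. If it is not in $E$ then it
lies over $U-\Delta$, so its type is among $I_1,\dots,I_{j-1}$. If it is
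in $\widetilde{U}\cap E=\PP(N)$ then some $v_i$ does not vanish at it, so
$x'_i$ differs there from $x'_{o(b)}$, where $i\in b$. The sections of
different blocks lie in different summands. So the type has more blocks
than $I$, and it is again among $I_1,\dots,I_{j-1}$. By $(\ast)$,
$z|_{\widetilde{U}}=0$.

Now multiply (\ref{divisors}) by $z$ and apply $\rho_{\ast}$. By Corollary
\ref{theta} this gives
$$Z(X)|_U=\delta_{\ast}p_{\ast}Z(L_I,v)
=\delta_{\ast}\theta_I(Z)\bigl(c(V_b),c(F_b)\bigr),$$
which is the restriction of $\Delta_{I\ast}\theta_I(Z)$ to $U$. \qed

\begin{theorem}\label{main} For any universally defined cycle $Z$ of
codimension $w$ there are unique homogeneous polynomials
$P_I\in R^{\otimes I}$ of degrees $w-d(k-|I|)$ such that
$$Z(X)=\sum_I\Delta_{I\ast}P_I\quad\mbox{in }\CH^w(X^{k/B})$$
for all families $X\to B$. \end{theorem}
{\it Proof.} Set $Z_0=Z$, and define recursively
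$$P_{I_j}=\theta_{I_j}(Z_{j-1}),\qquad
Z_j=Z_{j-1}-\Delta_{I_j\ast}P_{I_j}.$$
Each $Z_j$ is universally defined. By Proposition \ref{step} and
induction, $Z_j(X)$ vanishes on $U_j(X)$ for all families. So $Z_M=0$.
The uniqueness follows from Lemma \ref{unique}. \qed

\begin{corollary}\label{local} Any universally defined cycle is
compatible with the restriction to open subsets of $X$. It is determined
by its values on the linear families pointed by the zero sections.
\end{corollary}
{\it Proof.} The first claim is clear for $\Delta_{I\ast}P_I$. The second
is Lemma \ref{unique}. \qed

\section{From cohomology to Chow groups}\label{cohom}
From now on $K=\Lambda=\CC$ and $r=0$. Cohomology has complex
coefficients, and $[\,\cdot\,]$ is the cycle class. In this section we
show that the values of $Z$ on all individual varieties are linear
functions of one cohomology class.

Let $\Pi$ be the disjoint union of the varieties
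$\PP^{\lambda_1}\times\dots\times\PP^{\lambda_s}$ over all partitions
$\lambda$ of the integer $d$. Let $X_0$ be the disjoint union of $k$
copies of $\Pi$.

\begin{proposition}\label{detect} For any smooth variety $X$ of pure
dimension $d$ there is a linear map
$\ell_X:H^{\bullet}(X_0^k)\to\CH^{\bullet}(X^k)$ such that
$Z(X)=\ell_X([Z(X_0)])$ for all universally defined cycles $Z$.
\end{proposition}
{\it Proof.} Let $\overline{R}$ be the quotient of $R$ by the elements
of degree $>d$. By Theorem \ref{main}, both $Z(X)$ and $[Z(X_0)]$ are
linear functions of the image $(\overline{P}_I)$ of $(P_I)$ in
$\bigoplus_I\overline{R}^{\otimes I}$. It suffices to show that the second
function is injective.

The map $\overline{R}\to H^{\bullet}(\Pi)$ is injective. Indeed, if a
homogeneous $P$ of degree $j\le d$ is sent to zero then the Chern number
$c_1^{d-j}P$ vanishes on all components of $\Pi$. The matrix of the Chern
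numbers of these components is invertible \cite[Theorem 16.7]{MS}, so
$P=0$. By the K\"unneth formula,
$\overline{R}^{\otimes I}\to H^{\bullet}(\Pi^I)$ is injective as well.

Suppose that $\sum_J\Delta_{J\ast}\overline{P}_J=0$ in
$H^{\bullet}(X_0^k)$, and take $I$ with $\overline{P}_I\neq 0$ and $|I|$
maximal. Assign different copies of $\Pi$ to the blocks of $I$. Restrict
to the open and closed subset $\Pi^k\subseteq X_0^k$ where each
coordinate lies in the copy assigned to its block. This subset meets
$\Delta_J$ only if $J$ refines $I$, so $\Delta_{I\ast}\overline{P}_I=0$ in
$H^{\bullet}(\Pi^k)$. Pushing forward by a projection $\Pi^k\to\Pi^I$ left
inverse to $\Delta_I$, we get $\overline{P}_I=0$, a contradiction. \qed

\section{The case of Hilbert schemes of surfaces}\label{hilb}
In this section we lift the crepant resolution conjecture for the
Hilbert--Chow morphism from the cohomology of toric surfaces to the Chow
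motives of all surfaces.

Let $S$ be a smooth projective surface, and
$h:S^{[n]}\to S^n/{\mathfrak S}_n$ be the Hilbert--Chow morphism. The
determinant of the tautological bundle $\cO^{[n]}$ is $h$-ample. Consider
the stack $\overline{{\mathcal M}}_m$ of three-pointed stable maps of genus
$0$ to $S^{[n]}$ which are contracted by $h$ and have degree $m\ge 0$ on
$\det\cO^{[n]}$. Set
$$\mu_m={\rm ev}_{\ast}[\overline{{\mathcal M}}_m]^{{\rm vir}}
\in\CH_{2n}((S^{[n]})^3),\qquad\mu(q)=\sum_{m\ge 0}\mu_mq^m.$$
We view $\mu_m$ as a morphism of Chow motives
${\mathfrak h}(S^{[n]})^{\otimes 2}\to{\mathfrak h}(S^{[n]})$. The usual
product is $\mu_0$.

Recall the orbifold motive \cite{FG,FTV}. For $\sigma\in{\mathfrak S}_n$
with $l(\sigma)$ cycles, let $S^{\sigma}\cong S^{l(\sigma)}$ be its fixed
locus in $S^n$, and $a(\sigma)=n-l(\sigma)$. Set
${\mathfrak M}=\bigoplus_{\sigma}{\mathfrak h}(S^{\sigma})(-a(\sigma))$. The
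product $\mu_{{\rm orb}}$ on ${\mathfrak M}$ has components only in the
positions $(\sigma,\tau,\sigma\tau)$. Such a component is the push-forward,
under the diagonal map
$S^{\sigma}\cap S^{\tau}\to S^{\sigma}\times S^{\tau}\times S^{\sigma\tau}$, of
$$\prod_{\omega}{\rm pr}_{\omega}^{\ast}c_2(T_S)^{g(\omega)},\qquad
2g(\omega)=\#\omega+2-\#(\omega/\sigma)-\#(\omega/\tau)-\#(\omega/\sigma\tau).$$
Here $\omega$ runs over the orbits of $\langle\sigma,\tau\rangle$ in
$\{1,\dots,n\}$, and $\omega/\sigma$ is the set of cycles of $\sigma$ in
$\omega$. The group ${\mathfrak S}_n$ acts on ${\mathfrak M}$ by
conjugating $\sigma$ and permuting the coordinates. Let $\varepsilon$ be
the averaging projector. The orbifold motive of $[S^n/{\mathfrak S}_n]$ is
the algebra $\varepsilon{\mathfrak M}$.

Let $\Gamma_{\sigma}\subset S^{\sigma}\times S^{[n]}$ be the reduced closure
of the set of pairs $(x,\xi)$ such that $h(\xi)=x_1+\dots+x_n$ and
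different cycles of $\sigma$ carry different points. Set
$$\Psi=\frac{1}{n!}\sum_{\sigma}(\sqrt{-1})^{a(\sigma)}\,\Gamma_{\sigma}:
{\mathfrak M}\longrightarrow{\mathfrak h}(S^{[n]}).$$
Clearly, $\Psi\circ\varepsilon=\Psi$. The identity to be proved is
\begin{equation}\label{mult} \mu(-1)\circ(\Psi\otimes\Psi)
=\Psi\circ\mu_{{\rm orb}}\circ(\varepsilon\otimes\varepsilon).\end{equation}
We use two known results.

\begin{theorem}[\cite{dCM}]\label{dCM} For a connected smooth projective
surface $S$, the morphism $\Psi$ induces an isomorphism of Chow motives
$\varepsilon{\mathfrak M}\stackrel{\sim}{\longrightarrow}
{\mathfrak h}(S^{[n]})$. \qed \end{theorem}

\begin{theorem}[\cite{Ch}, building on \cite{OP,BG}]\label{toric} For a
smooth projective toric surface $S$, the series $\sum_m[\mu_m]q^m$ with
coefficients in $H^{\bullet}((S^{[n]})^3)$ is the expansion of a rational
function without a pole at $q=-1$, and (\ref{mult}) holds in cohomology.
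\qed \end{theorem}

{\sc Remark.} The theorem of \cite{Ch} is torus-equivariant, and compares
the three-point functions after the substitution $q=-e^{\sqrt{-1}u}$.
Theorem \ref{toric} is its non-equivariant limit at $u=0$. The map $\Psi$
is written there in the Nakajima basis: if $\lambda_1,\dots,\lambda_l$ are
the cycle lengths of $\sigma$ then $\Gamma_{\sigma}$ sends
$\alpha_1\otimes\dots\otimes\alpha_l$ to ${\mathfrak a}_{-\lambda_1}(\alpha_1)
\cdots{\mathfrak a}_{-\lambda_l}(\alpha_l)|0\rangle$. The choice of
$\sqrt{-1}$ does not matter, since $(-1)^{a(\sigma)}$ is a character of
${\mathfrak S}_n$.

\begin{lemma}\label{union} Theorem \ref{toric} holds also for a disjoint
union $S=S_1\sqcup\dots\sqcup S_t$ of smooth projective toric surfaces.
\end{lemma}
{\it Proof.} The scheme $S^{[n]}$ is the disjoint union of the products
$\prod_jS_j^{[n_j]}$ with $\sum_jn_j=n$. On such a product
$\det\cO^{[n]}$ is the exterior product of the $\det\cO^{[n_j]}$, and a
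curve is contracted if and only if all its projections are. By Behrend's
product formula \cite{Be}, the three-point genus $0$ invariants of a
product of smooth projective varieties are the products of those of the
factors. So the series $[\mu(q)]$ of this component is the tensor product
of the series of the $S_j^{[n_j]}$.

The algebra ${\mathfrak M}$ is a product of algebras indexed by the
components of $S^n$. A component with $n_j$ coordinates in $S_j$
contributes the tensor product of the algebras ${\mathfrak M}$ of the pairs
$(S_j,n_j)$. There are $n!/\prod_jn_j!$ such components. They are permuted
transitively by ${\mathfrak S}_n$, with stabilizer
$\prod_j{\mathfrak S}_{n_j}$. Hence $\varepsilon{\mathfrak M}$ is the product,
over $(n_j)$, of the tensor products of the orbifold motives of the pairs
$(S_j,n_j)$. Since $\frac{1}{n!}\cdot\frac{n!}{\prod n_j!}=\prod\frac{1}{n_j!}$,
the map $\Psi$ is, on each factor, the tensor product of the maps $\Psi$
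of these pairs. It remains to apply Theorem \ref{toric} to each $S_j$. \qed

\subsection{The two products in families} Let ${}^t\Psi$ be the transpose
of $\Psi$. Set
$$\Theta_m={}^t\Psi\circ\mu_m\circ(\Psi\otimes\Psi),\qquad
\Theta={}^t\Psi\circ\Psi\circ\mu_{{\rm orb}}\circ
(\varepsilon\otimes\varepsilon).$$
The components of these morphisms are indexed by the triples
$(\sigma,\tau,\upsilon)$ of permutations. They are classes on
$S^{\sigma}\times S^{\tau}\times S^{\upsilon}=S^k$, where
$k=l(\sigma)+l(\tau)+l(\upsilon)$.

\begin{lemma}\label{universal} Each component of $\Theta_m$ and of
$\Theta$ is the value on $S$ of a universally defined cycle (with $d=2$)
which does not depend on $S$. \end{lemma}
{\it Proof.} Let now $S\to B$ be any family of surfaces. Set
$H={\rm Hilb}^n(S/B)$, $Q=S^{n/B}/{\mathfrak S}_n$, and let
$S^{\sigma}\subseteq S^{n/B}$ be the fixed locus of $\sigma$. The smooth
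varieties $H$ and $S^{\sigma}$ are smooth over $B$ and projective over
$Q$, and all these schemes commute with base change. In a fibre product
over $B$ of copies of $H$ and of the $S^{\sigma}$, call
{\sl coincidence locus} the closed subset where all factors have the
same image in $Q$. It is proper over each factor.

We claim that $\varepsilon$, $\mu_{{\rm orb}}$, $\Gamma_{\sigma}$ and $\mu_m$
extend to classes in the Chow groups of the coincidence loci, compatible
with the refined Gysin pull-back along any morphism $B'\to B$ of smooth
varieties. For $\varepsilon$ and $\mu_{{\rm orb}}$ this is clear, since they
are made of relative diagonals and $c_2(T_{S/B})$.

Define $\Gamma_{\sigma}$ as above, and write $l=l(\sigma)$. Let
$G\subseteq S^{\sigma}\times_BH$ be the coincidence locus, and $G^{\circ}$
be its open part, with the reduced structure, where the $l$ points are
distinct. The fibre of $h$ over a zero-cycle supported at $s$ points is a
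product of punctual Hilbert schemes, of dimension $n-s$ \cite{Br}. So the
fibres of $G-G^{\circ}$ over $B$ have dimension $<n+l$. Relative \'etale
coordinates at the $l$ points show that $G^{\circ}$ is a locally trivial
fibration over an open subset of $S^{\sigma}$, whose fibre is a product of
reduced punctual Hilbert schemes. Thus $G^{\circ}$ is flat over $B$, of
relative dimension $n+l$, and commutes with base change. Therefore the
pull-back of $\Gamma_{\sigma}$ and the cycle $\Gamma_{\sigma}$ of the family
over $B'$ agree on the open part. They are then equal, since its
complement has smaller dimension.

Let $\overline{{\mathcal M}}_m$ be the stack of stable maps as above to the
fibres of the projective morphism $H\to Q$. It is proper over $Q$. It is
open in the stack of stable maps to the fibres of $H\to B$, because being
contracted means having degree zero on an ample line bundle of $Q$. So it
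carries the usual perfect obstruction theory
$(R\pi_{\ast}f^{\ast}T_{H/B})^{\vee}$, where $\pi$ is the universal curve
and $f$ is the universal map, relative to the product of $B$ with the
stack of prestable curves. This theory commutes with base change. A
morphism $B'\to B$ is a regular embedding followed by a smooth
projection, so the virtual classes are compatible with the Gysin
pull-back by \cite[Proposition 7.2]{BF}. The evaluation map is proper and
takes values in the coincidence locus of $H^{3/B}$. This proves the claim
for $\mu_m$.

A component of $\Theta_m$ or $\Theta$ is a linear combination, with fixed
coefficients, of composites of these correspondences. To form such a
composite over $B$, pull the correspondences back to the fibre product of
all the factors involved and take their intersection product with
supports. It is a class on the coincidence locus, so it can be pushed
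forward to $S^{\sigma}\times_BS^{\tau}\times_BS^{\upsilon}=S^{k/B}$. Each of
these operations commutes with the refined Gysin pull-back
\cite[Theorems 6.2, 6.4 and \S 8.1]{Fu}. For a projective surface over a
point this is the usual composition of correspondences. \qed

\begin{theorem}\label{crepant} Let $S$ be a connected smooth projective
complex surface and $n\ge 1$. The classes $\mu_m$ span a
finite-dimensional subspace of $\CH_{2n}((S^{[n]})^3)$. The series $\mu(q)$
is the expansion of a rational function with values in this subspace and
without a pole at $q=-1$. The morphism $\Psi$ is an isomorphism of algebra
objects in the category of complex Chow motives
$$(\varepsilon{\mathfrak M},\mu_{{\rm orb}})
\stackrel{\sim}{\longrightarrow}({\mathfrak h}(S^{[n]}),\mu(-1)).$$
In particular, the quantum corrected Chow ring of $S^{[n]}$ is isomorphic
to the orbifold Chow ring of $[S^n/{\mathfrak S}_n]$. \end{theorem}
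{\it Proof.} Fix a triple $(\sigma,\tau,\upsilon)$, and denote by $Z_m$ and
$Z$ the universally defined cycles which Lemma \ref{universal} attaches to
the corresponding components of $\Theta_m$ and $\Theta$. The surface $X_0$
of \S\ref{cohom} is a disjoint union of copies of $\PP^2$ and
$\PP^1\times\PP^1$. By Lemma \ref{union}, $\sum_m[Z_m(X_0)]q^m$ is a
rational function with values in the finite-dimensional space
$H^{\bullet}(X_0^k)$, regular at $q=-1$ and equal to $[Z(X_0)]$ there.

Apply the linear map $\ell_S$ of Proposition \ref{detect}, for each triple.
We see that, for the surface $S$, the series $\sum_m\Theta_mq^m$ is a
rational function with values in a finite-dimensional space of Chow
correspondences, regular at $q=-1$ and equal to $\Theta$ there.

By Theorem \ref{dCM}, there is $\Phi:{\mathfrak h}(S^{[n]})\to{\mathfrak M}$
with $\Psi\circ\Phi={\rm id}$ and $\Phi\circ\Psi=\varepsilon$. Then
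$$\mu_m={}^t\Phi\circ\Theta_m\circ(\Phi\otimes\Phi).$$
This gives the assertions on $\mu(q)$, and also
$$\mu(-1)={}^t\Phi\circ\Theta\circ(\Phi\otimes\Phi)
=\Psi\circ\mu_{{\rm orb}}\circ(\Phi\otimes\Phi).$$
Composing with $\Psi\otimes\Psi$ gives (\ref{mult}). Finally, $\Psi$
preserves the unit, since $\Gamma_{{\rm id}}$ has degree $n!$ over
$S^{[n]}$. \qed

\end{document}
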